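\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\p{\partial}
\def\na{\nabla}
\def\mez{\frac12}
\def\Rr{\mathbb{R}}
\def\Cc{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Nn{\mathbb{N}}
\def\Zz{\mathbb{Z}}
\def\Dd{\mathbb{D}}
\def\cN{\mathcal{N}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\rH{\mathring{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\RE}{Re}

\title[Universal dynamics of the free boundary Stokes equations]{On universal dynamics of the free boundary Stokes equations driven by a traveling pressure}
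\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a three-dimensional layer of viscous incompressible fluid subject to gravity, surface tension, and a periodic surface pressure that translates at constant speed. At small speed this problem is known to have a locally unique traveling wave, which is asymptotically stable for the Stokes equations. We prove that at large speed the free boundary Stokes equations are dynamically universal: for any depth, gravity and surface tension, every flow on a compact manifold occurs on an attracting invariant manifold, up to an arbitrarily small $C^r$ error, for a suitable pressure profile. In particular, a single pressure can generate arbitrarily many stable and unstable traveling waves, stable time-periodic waves, and chaotic attractors, without inertia and at arbitrarily small wave amplitude. We also obtain arbitrarily many coexisting traveling waves for the Navier-Stokes equations. The proof converts a fast pressure into a slope-dependent tangential stress by means of Lie brackets, and uses this stress as a feedback control.
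\end{abstract}

\keywords{traveling waves, free boundary, Stokes equations, nonuniqueness, instability, realization of vector fields}
\thanks{\emph{MSC Classification: 35R35, 35Q35, 35C07, 37L10, 37D45.}}

\maketitle
\tableofcontents

\section{Introduction}
A pressure pattern that moves steadily over a horizontal layer of viscous fluid supplies the energy needed to sustain a traveling surface wave. The rigorous study of such waves began with Leoni and Tice \cite{LT}, who constructed them for small forcing; see \cite{KT, ST} for periodic, inclined and slowly traveling variants. For Darcy flow, small waves were constructed and proved stable in \cite{NT}, large slow waves were constructed and proved stable in \cite{BrN}, and global continua of waves were found in \cite{N, NS}. For the Stokes and Navier-Stokes equations, Banihashemi and Nguyen \cite{BaN} showed that a periodic pressure of any size generates a locally unique wave when it moves slowly enough, and that this wave is asymptotically stable for the Stokes dynamics. On an incline, gravity alone can sustain waves \cite{STbore, AW}.

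The stability theorems in \cite{NT, BrN, BaN} describe a simple picture, which \cite{BaN} contrasts with the instability of inviscid Stokes waves: a traveling pressure selects a wave, and the surface relaxes to it. It is natural to ask how much of this picture is due to viscosity and how much to the smallness of the speed or the forcing. Experiments on water \cite{DCDA} show distinct steady states and time-periodic shedding as the speed grows, but inertia is essential there. To our knowledge, no example of nonuniqueness, instability or persistent unsteady motion was known for the problem in \cite{BaN}. We show that all three occur without inertia, and that in fact {\it every} structurally stable finite-dimensional dynamics occurs.

Realization theorems of this kind go back to the work of Fiedler and Pol\'a\v{c}ik \cite{FP} and Dancer and Pol\'a\v{c}ik \cite{DP} on parabolic equations whose nonlinearity can be chosen. In fluid mechanics they were obtained by Vakulenko \cite{V} for Marangoni convection in a fixed domain, and by Torres de Lizaur \cite{TdL} for the Euler equations on manifolds of high dimension. In our problem the nonlinearity and the physical constants are given, and there is no adjustable force in the bulk. The only function at our disposal is a scalar pressure on the free surface.

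\subsection{The free boundary Stokes and Navier-Stokes equations}
Let $\T=\Rr/2\pi\Zz$. The fluid occupies $\Omega_\eta=\{(x,y)\in\T^2\times\Rr: -b<y<\eta(x,t)\}$, and the pressure $\phi(x-\gamma te_1)$ is applied to its upper boundary $\Sigma_\eta$. In the frame moving with this pressure, and with gravity absorbed in $p$, the equations are
\begin{equation}\label{sys}
\begin{cases}
\alpha\big(\p_tv+(v-\gamma e_1)\cdot\na v\big)-\Delta v+\na p=0,\quad \dv v=0&\text{in }\Omega_\eta,\\
(pI-\Dd v)\cN=(\sigma\cH(\eta)+g\eta+\phi)\cN&\text{on }\Sigma_\eta,\\
\p_t\eta=\gamma\p_1\eta+v\cdot\cN&\text{on }\Sigma_\eta,\\
v=0&\text{on }\{y=-b\}.
\end{cases}
\end{equation}
Here $\Dd v=\na v+(\na v)^T$, $\cN=(-\na\eta,1)$ and $\cH(\eta)=-\dv(\na\eta/|\cN|)$. The Stokes and Navier-Stokes cases are $\alpha=0$ and $\alpha=1$. The mean of $\eta$ is conserved and we set it to zero, so that $b$ is the mean depth. A {\it traveling wave} is a time-independent solution of \eqref{sys}.

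Let $\Psi[\eta]$ be the normal-stress to normal-Dirichlet operator of \cite{BaN}: $\Psi[\eta]\chi=v\cdot\cN$, where $v$ is the Stokes flow with $(pI-\Dd v)\cN=\chi\cN$. For $\alpha=0$ the system reduces to
\begin{equation}\label{main}
\p_t\eta=\gamma\p_1\eta+\Psi[\eta]\big(\sigma\cH(\eta)+g\eta+\phi\big).
\end{equation}
We fix an integer $s\ge6$, write $\rH^s$ for the functions in $H^s$ with mean zero, and consider solutions in $C_t\rH^{s+1}\cap C^1_t\rH^s$. A compact invariant set is {\it asymptotically stable} if solutions starting sufficiently near it are global, stay in any prescribed neighborhood of it, and converge to it.

\subsection{Main results}
\begin{theo}\label{theo1}
Let $b>0$, $\sigma>0$ and $g\ge0$. Let $Y$ be a smooth vector field on a compact manifold $M$ without boundary, let $r\ge1$ be an integer, and let $\eps>0$. There exist $K_1,K_2\in\Nn$ and $\gamma_0>0$ with the following property. Let $\mathcal X$ be the space of functions in $\rH^{s+1}(\T^2)$ with period $2\pi/K_j$ in $x_j$, $j=1,2$. For every $|\gamma|\ge\gamma_0$ there exist a smooth pressure $\phi$ with these periods, a vector field $\tilde Y$ on $M$ with $\|\tilde Y-Y\|_{C^r}<\eps$, a constant $c>0$, and a continuous injective map $\iota:M\to\mathcal X$ such that:
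\begin{enumerate}
\item[(i)] For every integral curve $m(t)$ of $\tilde Y$, the function $\eta(t)=\iota(m(ct))$ solves \eqref{main}, and $\|\eta(t)\|_{H^{s+1}}<\eps$.
\item[(ii)] The set $\iota(M)$ is asymptotically stable for \eqref{main} in $\mathcal X$. So is $\iota(\mathcal A)$, for every compact invariant set $\mathcal A\subset M$ that is asymptotically stable for $\tilde Y$.
\end{enumerate}
\end{theo}

\begin{coro}\label{coro}
Let $b,\sigma>0$, $g\ge0$ and $N\in\Nn$. For every sufficiently large $|\gamma|$ there is a smooth periodic pressure for which \eqref{main}, posed in a space $\mathcal X$ as above, has simultaneously
\begin{enumerate}
\item[(i)] $N$ asymptotically stable traveling waves and $N$ Lyapunov unstable traveling waves;
\item[(ii)] $N$ asymptotically stable nonconstant periodic orbits;
\item[(iii)] an asymptotically stable compact set on which the dynamics is conjugate to a transitive Anosov flow, and thus has positive topological entropy.
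\end{enumerate}
\end{coro}

The multiplicity of traveling waves survives in the presence of inertia.

\begin{theo}\label{theo2}
Let $\sigma>0$, $g\ge0$ and $N\in\Nn$. For every sufficiently large $|\gamma|$ there is $b_0>0$ such that the following holds. For each $b\in(0,b_0)$ there is a smooth pressure on $\Rr^2$, doubly periodic with periods proportional to $b$, for which \eqref{sys} with $\alpha=1$ has at least $N$ distinct traveling waves with these periods, speed $\gamma$, and mean depth $b$.
\end{theo}

We make a few remarks on these results.
\begin{itemize}
\item[(1)] The motion of the pressure is necessary. For $\gamma=0$ the energy $\int(\sigma|\cN|+\frac g2\eta^2+\phi\eta)$ decreases strictly along nonstationary solutions of \eqref{main}.
\item[(2)] Our pressures have the form $\phi_0(x_2)+|\gamma|^{1/2}\psi(x)$, with $\phi_0$ and $\psi$ bounded independently of $\gamma$. Thus the pressure is large although the waves are small. The uniqueness and stability found in \cite{BaN} at small speed fail at large speed even in an arbitrarily small neighborhood of the flat surface.
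\item[(3)] Stability refers to perturbations with the periods $2\pi/K_j$. These depend on both horizontal variables and obey no other symmetry. We make no claim about perturbations with longer periods.
\item[(4)] The proof uses both horizontal directions. It leaves open the case of a two-dimensional fluid, as well as the time-dependent statements for $\alpha=1$.
\end{itemize}

\subsection{Method of proof}
\subsubsection{From pressure to tangential stress}
A pressure of size $\sqrt\gamma$ moving at speed $\gamma\gg1$ is a rapidly oscillating control, so its net effect is a sum of Lie brackets. This principle is classical for ordinary differential equations \cite{KJ} and for swimming in Stokes flow \cite{SW}. To implement it without loss of derivatives we change variables on the space of parametrized surfaces, in the spirit of \cite{EM}. For a short ripple $c(x_2)\cos(\kappa\xi\cdot x)$, the bracket tends as $\kappa\to\infty$ to the flow driven by a horizontal surface force proportional to $c^2\mathfrak m(\xi,\na\eta)\xi$, where $-\mathfrak m$ is the principal symbol of $\Psi[\eta]$. We obtain this convergence only in a weak norm, and upgrade it to the norm required by parabolic theory by spreading the force over many ripples of widely separated frequencies. Varying $\xi$, we can then approximate any force along $e_2$ that is a function of $x_2$ and an even polynomial in $\p_2\eta$.

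\subsubsection{From tangential stress to feedback}
A tangential stress deforms a flat surface only through its interaction with the bottom, and this effect decays exponentially with the wavenumber. In a deep layer, a strong slope-dependent stress therefore senses all Fourier modes of $\eta$ but acts only on the first. A weak steady surface current couples the first mode to the others. The resulting feedback system allows us to create a Jordan block of any size at the eigenvalue zero, with the rest of the spectrum stable. Pole assignment was used for a related purpose in \cite{FP}.

\subsubsection{From feedback to arbitrary flows}
As in \cite{FP, DP}, prescribing the Taylor coefficients of the equation on the center manifold comes down to the algebraic independence of certain eigenfunctions. We prove it by a monodromy argument. The ability to prescribe a finite jet is an open property, so it passes through all of the above limits. Finally, a rescaling shows that small jets at a large Jordan block contain every flow on a compact manifold, up to a small error.

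\subsection{Organization of the paper}
Section \ref{sec:G} contains estimates for the Stokes problem with oscillating boundary stress. Section \ref{sec:fast} reduces a fast pressure to an effective stress. In Section \ref{sec:univ} we define universal families and show that they realize arbitrary flows, and in Section \ref{sec:constr} we construct a universal family of stresses. The main results are proved in Section \ref{sec:proofs}. The appendix states the invariant manifold theorems that we use and proves a lemma on ordinary differential equations.

\section{The stress to Dirichlet operator}\label{sec:G}
We write $\|\cdot\|_r$ for the norm of $H^r(\T^2)$, identify $\xi\in\Rr^2$ with $(\xi,0)\in\Rr^3$, and sum over $j=1,2$ in expressions such as $\p_j(hSe_j)$. A map between Hilbert spaces is called {\it smooth} if its derivatives of all orders exist and are bounded on its domain. Convergence of such maps means uniform convergence of all derivatives.

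For small $w\in H^{s+1}(\T^2;\Rr^3)$, let $\Gamma_w(x)=(x,0)+w(x)$ and $\cN_w=\p_1\Gamma_w\times\p_2\Gamma_w$. Given $f:\T^2\to\Rr^3$, consider in the region between the bottom and the surface $\Gamma_w$ the problem
\begin{equation}\label{stokes}
S=\Dd v-pI,\quad \dv S=0,\quad \dv v=0,\quad (S\circ\Gamma_w)\cN_w=f,\quad v|_{y=-b}=0.
\end{equation}
We set $\cG[w]f=v\circ\Gamma_w$. For graphs we write $\cG[\eta]=\cG[\eta e_3]$, so that $\Psi[\eta]\chi=-\cN\cdot\cG[\eta](\chi\cN)$. By the divergence theorem, $\cN_w\cdot\cG[w]f$ has mean zero.

\begin{lemm}\label{lem:G}
There is $\rho=\rho(b,s)>0$ such that $\cG$ extends to a bounded holomorphic map from the complex ball $\|w\|_{s+1}<\rho$ to $\cL(H^{s-1},H^s)\cap\cL(H^s,H^{s+1})$. On this ball, for $0\ne\zeta\in\Zz^2$, the function $u=e^{-i\zeta\cdot x}\cG[w](e^{i\zeta\cdot x}f)$ satisfies
\begin{equation}\label{osc}
\|u\|_{s+l}\le C(b,s)|\zeta|^l\|f\|_s,\qquad l=-1,0,1.
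\end{equation}
The same statements hold with $s-1$ in place of $s$.
\end{lemm}
\begin{proof}
Let $\Omega=\T^2\times(-b,0)$ and $\bar w=(1+y/b)e^{y|D|}w$. Pulled back by $\mathrm{id}+\bar w$, problem \eqref{stokes} becomes
\begin{equation}\label{flat}
\dv v=h,\qquad v|_{y=-b}=0,\qquad\int_\Omega(\Dd v-pI+G):\na\varphi=\langle f,\varphi|_{y=0}\rangle
\end{equation}
for all $\varphi\in H^1(\Omega)$ vanishing on the bottom. Here $G$ and $h$ are linear in $(\na v,p)$, with coefficients that are rational functions of $\na\bar w$ vanishing at $0$. Each such coefficient $a$ depends holomorphically on small $w$, and
\[
\|a\|_{L^\infty_yH^s_x}+\|\na a\|_{L^2_yH_x^{s-1/2}}\le C\|w\|_{s+1}.
\]
If $(G,h,f)$ are regarded as data, \eqref{flat} is the Stokes problem in a flat layer. Its solution operator $(G,h,f)\mapsto(\na v,p)$ is bounded from $H^l(\Omega)\times H^l(\Omega)\times H^{l-1/2}(\T^2)$ to $H^l(\Omega)$ for $l=0,1$; see \cite[Section 2]{BaN}. It commutes with the horizontal multiplier $\Lambda=\langle D-\zeta\rangle$.

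Since $\Lambda^{-r}L^2(\T^2)=e^{i\zeta\cdot x}H^r(\T^2)$, multiplication by $a$ has norm $O(\|w\|_{s+1})$ on $\Lambda^{-r}H^l(\Omega)$, uniformly in $\zeta$, for
\[
(l,r)=(0,s),\quad(0,s-\tfrac12),\quad(1,s-\tfrac12).
\]
In the last case we use $\Lambda^{-r}H^1(\Omega)\subset L^\infty_y(e^{i\zeta\cdot x}H^r)$ for the term containing $\na a$. Hence \eqref{flat} is solved by a Neumann series that is holomorphic in $w$. Taking traces, we find for these three pairs
\begin{equation}\label{weighted}
\|\langle D+\zeta\rangle^{l+\mez}u\|_r\le C\|\langle D+\zeta\rangle^{l-\mez}f\|_r.
\end{equation}
For $\zeta=0$, the second and third pairs give the first assertion.

The first pair gives $\|u\|_s\le C\|f\|_s$. The second pair and two uses of $\langle\zeta\rangle\le C\langle n\rangle\langle n+\zeta\rangle$ give
\[
\|u\|_{s-1}\le C|\zeta|^{-\mez}\|\langle D+\zeta\rangle^\mez u\|_{s-\mez}\le C|\zeta|^{-1}\|f\|_s.
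\]
Finally, the frequencies $|n|\le2|\zeta|$ contribute at most $C|\zeta|\|u\|_s$ to $\|u\|_{s+1}$. By the third pair, the other frequencies contribute at most $C|\zeta|^{1/2}\|f\|_s$.
\end{proof}

We will shrink $\rho$ finitely many times, always in a way that depends only on $b$ and $s$.

\begin{lemm}\label{lem:shape}
Let $\|\eta\|_{s+1}<\rho$ and let $(v,S)$ solve \eqref{stokes} with $w=\eta e_3$. The traces of $\na v$ and $S$ on $\Sigma_\eta$ are linear functions of $f$ and $\na(\cG[\eta]f)$, with coefficients analytic in $\na\eta$. For smooth $\eta,f,h$, with all quantities evaluated on $\Sigma_\eta$,
\begin{align}
D_\eta(\cG[\eta]f)h&=h\,\p_yv+\cG[\eta]\p_j(hSe_j),\label{shape1}\\
D_\eta(\cN\cdot\cG[\eta]f)h&=-\p_j(hv_j)+\cN\cdot\cG[\eta]\p_j(hSe_j).\label{shape2}
\end{align}
\end{lemm}
\begin{proof}
Given the tangential derivatives of $v$, the relations $S\cN=f$ and $\dv v=0$ are four linear equations for $(\p_yv,p)$. They are uniquely solvable for $\na\eta=0$, and hence for small $\na\eta$.

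Next, $\dv S=0$ and $\dv v=0$ imply $\p_j(Se_j|_{\Sigma_\eta})=-(\p_yS)\cN$ and $\p_j(v_j|_{\Sigma_\eta})=-\p_yv\cdot\cN$. Differentiating $S\cN=f$ in $\eta$, we see that the Eulerian variation of $v$ is the Stokes flow with boundary stress $\p_jh\,Se_j-h(\p_yS)\cN=\p_j(hSe_j)$. Both formulas follow.
\end{proof}

\begin{lemm}\label{lem:symbol}
(i) If $\eta$ and $f$ do not depend on $x_1$, then $\cN\cdot\cG[\eta]f$ does not depend on $f_1$. On $(f_2,f_3)e^{imx_2}$, $m\ne0$, the operator $\cG[0]$ acts by the matrix
\begin{equation}\label{matrix}
\begin{pmatrix}\cG_{22}&\cG_{23}\\ \cG_{32}&\cG_{33}\end{pmatrix}
=\frac1{2m(\cosh^2t+t^2)}\begin{pmatrix}\sinh t\cosh t+t&it^2\\-it^2&\sinh t\cosh t-t\end{pmatrix},\qquad t=bm.
\end{equation}
On $\T^2$ we have $\Psi[0]=-\cG_{33}(|D|)$.

(ii) If $\eta$ and $c$ are smooth and $0\ne\xi\in\Zz^2$, then $\kappa e^{-i\kappa\xi\cdot x}\Psi[\eta](ce^{i\kappa\xi\cdot x})\to-c\,\mathfrak m(\xi,\na\eta)$ uniformly as $\kappa\to\infty$, where
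\begin{equation}\label{symbol}
\mathfrak m(\xi,\na\eta)=\frac{|\cN|^2}{2\sqrt{|\cN|^2|\xi|^2-(\xi\cdot\na\eta)^2}}.
\end{equation}
\end{lemm}
\begin{proof}
(i) The stress $f_1e_1$ produces a flow $v_1(x_2,y)e_1$, which is tangent to the surface. For the other components write $(v_2,v_3)=(\varphi',-im\varphi)e^{imx_2}$. The equations and the bottom condition give $\varphi=c_1(\sinh\tau-\tau\cosh\tau)+c_2\tau\sinh\tau$ with $\tau=m(y+b)$. At $y=0$,
\begin{align*}
f_2&=\varphi''+m^2\varphi=2m^2\big(-c_1t\cosh t+c_2(\cosh t+t\sinh t)\big),\\
f_3&=im^{-1}(\varphi'''-3m^2\varphi')=2im^2\big(c_1(t\sinh t-\cosh t)-c_2t\cosh t\big).
\end{align*}
Solving for $c_1,c_2$ yields \eqref{matrix}. The formula for $\Psi[0]$ follows by rotation.

(ii) Problem \eqref{stokes} is an elliptic boundary value problem. Hence $\cG[\eta]$ is a classical pseudodifferential operator of order $-1$, whose principal symbol at each point is that of the tangent half-space; see \cite{Grubb}. Letting $b\to\infty$ in \eqref{matrix}, we see that in a half-space a unit normal stress of wavenumber $\omega>0$ produces the normal velocity $1/(2\omega)$. On the tangent plane, $e^{i\xi\cdot x}$ has wavenumber $\omega=(|\xi|^2-(\xi\cdot\na\eta)^2/|\cN|^2)^{1/2}$. So the principal symbol of $-\Psi[\eta]$ is $|\cN|/(2\omega)=\mathfrak m$.
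\end{proof}

\section{Rapidly traveling pressures}\label{sec:fast}
Let $\Xi\subset\{1\}\times\Zz$ be finite and let $\mathcal B$ be a ball in a finite-dimensional parameter space. Let $\phi_0(x_2)$ be smooth. For $\xi\in\Xi$, let $a_\xi(x_2,\mu)$ be smooth and positive for $\mu$ in a neighborhood of $\overline{\mathcal B}$. We consider the effective vector field
\begin{equation}\label{V}
V(\eta,\mu)=\Psi[\eta]\big(\sigma\cH(\eta)+g\eta+\phi_0\big)+\cN\cdot\cG[\eta]\Big(\sum_{\xi\in\Xi}a_\xi\,\mathfrak m(\xi,\na\eta)\,\xi\Big).
\end{equation}
It commutes with translations in $x_1$. For $\kappa_0\in\Nn$, we denote by $\rH^r_{\kappa_0}$ the functions in $\rH^r(\T^2)$ with period $2\pi/\kappa_0$ in $x_1$.

\begin{prop}\label{prop:fast}
There are $\rho_1,C>0$ depending only on $(b,s)$ such that the following holds. Given $\kappa_0,l\in\Nn$ and $\eps>0$, there exist $\gamma_0>0$ and a smooth function $\psi(x,\mu)$, of period $2\pi/\kappa_0$ in $x_1$, such that for $\gamma\ge\gamma_0$ and $\mu\in\mathcal B$, equation \eqref{main} with $\phi=\phi_0+\sqrt\gamma\,\psi$ is conjugate to
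\begin{equation}\label{conj}
\p_tu=\gamma\p_1u+\tilde V(u,\mu).
\end{equation}
The conjugacy $u\mapsto\eta$ is a homeomorphism from $U=\{u\in\rH^{s+1}_{\kappa_0}:\|u\|_{s+1}<\rho_1\}$ onto an open subset of $\rH^{s+1}_{\kappa_0}$, and $\|\eta\|_{s+1}\le C(\|u\|_{s+1}+\eps)$. The map $\tilde V:U\times\mathcal B\to\rH^s_{\kappa_0}$ is smooth, and $\|\tilde V-V\|_{C^l(U\times\mathcal B;H^s)}<\eps$.
\end{prop}

\subsection{Brackets of short ripples}
For a smooth function $a(x)$, regarded as a function on $\T^2\times\Rr$, let
\[
X_a(w)=-\cG[w]\big((a\circ\Gamma_w)\cN_w\big)
\]
be the surface velocity generated by the pressure $a$. By Lemma \ref{lem:G}, $X_a$ is a smooth map from the real ball of radius $\rho$ in $H^{s+1}$ into $H^{s+1}$, and likewise for $H^s$. We allow complex $a$ by linearity, and put $[X,X']=DX'\,X-DX\,X'$.

A vector field $Z$ on a graph is the sum of $he_3$, where $h=Z\cdot\cN$, and the tangent field $Z_j\p_j\Gamma_{\eta e_3}$. A tangent field only reparametrizes the surface. Hence \eqref{shape1} gives
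\begin{equation}\label{DX}
DX_a(\eta e_3)Z=(\na v_a)Z+\cG[\eta]\big(\p_j(hS_ae_j)+a\na h\big),
\end{equation}
where $(v_a,S_a)$ is the flow generated by $a$. By density, this identity holds in $H^s$ for $\eta,Z\in H^{s+1}$.

Fix $\xi\in\Xi$, and for $\kappa\in\Nn$ set
\[
c=\sqrt{a_\xi},\qquad a_\pm=ce^{\pm i\kappa\xi\cdot x},\qquad
R_\kappa(\eta,\mu)=\tfrac i2[X_{a_+},X_{a_-}](\eta e_3)-\cG[\eta]\big(a_\xi\mathfrak m(\xi,\na\eta)\xi\big).
\]

\begin{lemm}\label{lem:weak}
On $\{\|\eta\|_{s+1}<\rho\}\times\mathcal B$, the maps $R_\kappa$ and their derivatives of any fixed order are bounded in $H^s$ uniformly in $\kappa$. Moreover, $\sup\|R_\kappa\|_{s-1}\to0$ as $\kappa\to\infty$.
\end{lemm}
\begin{proof}
Let $(v_\pm,S_\pm)$ be generated by $a_\pm$, and let $h_\pm=\cN\cdot v_\pm$. By \eqref{DX},
\begin{equation}\label{bracket}
[X_{a_+},X_{a_-}]=(\na v_-)v_++\cG[\eta]\big(\p_j(h_+S_-e_j)+a_-\na h_+\big)-(+\leftrightarrow-).
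\end{equation}
Let $u_\pm$ and $q_\pm$ be the traces of $e^{\mp i\kappa\xi\cdot x}v_\pm$ and $e^{\mp i\kappa\xi\cdot x}(\na v_\pm,S_\pm)$. By Lemma \ref{lem:shape}, $q_\pm$ is linear in $c\cN$ and $(\na\pm i\kappa\xi)u_\pm$, with coefficients bounded in $H^s$. Thus \eqref{osc} gives
\[
\kappa\|u_\pm\|_{s-1}+\|u_\pm\|_s+\|q_\pm\|_{s-2}+\kappa^{-1}\|q_\pm\|_s\le C.
\]
The exponentials cancel in each product in \eqref{bracket}. The tame product estimate yields
\[
\|u_\pm q_\mp\|_s\le C\big(\|u_\pm\|_s\|q_\mp\|_{s-2}+\|u_\pm\|_{s-1}\|q_\mp\|_s\big)\le C,\qquad\|u_\pm q_\mp\|_{s-2}\le C/\kappa.
\]
Also, $a_\mp\na h_\pm=c(\na\pm i\kappa\xi)(\cN\cdot u_\pm)$ is bounded in $H^{s-1}$. Therefore \eqref{bracket} is bounded in $H^s$. These bounds hold on the complex ball, where the right-hand side of \eqref{bracket} is holomorphic in $\eta$ and quadratic in $c\in H^s$. Cauchy's estimates give the bounds on derivatives after shrinking $\rho$.

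By interpolation, the terms of \eqref{bracket} containing $u_\pm q_\mp$ tend to zero in $H^{s-1}$. So does the contribution of $c\na(\cN\cdot u_\pm)$. By Lemma \ref{lem:symbol}(ii), $\kappa\cN\cdot u_\pm\to-c\,\mathfrak m(\xi,\na\eta)$ in $L^2$ for each smooth real $\eta$ and each $\mu$. By Lemma \ref{lem:G} with $s-1$, these functions of $(\eta,\mu)$ are equicontinuous for the $H^s$ norm of $\eta$, in which our ball is precompact. So the convergence is uniform, and by interpolation it holds in $H^{s-2}$. Thus $a_-\na h_+-a_+\na h_-\to-2ic^2\mathfrak m\,\xi$ uniformly in $H^{s-2}$. Applying $\frac i2\cG[\eta]$ completes the proof.
\end{proof}

\begin{lemm}\label{lem:strong}
Given $\kappa_0$, $l$ and $\eps$, there are arbitrarily large multiples $\kappa_1<\dots<\kappa_N$ of $\kappa_0$ such that $N^{-1}\sum_iR_{\kappa_i}$ has norm less than $\eps$ in $C^l(\{\|\eta\|_{s+1}<\rho/2\}\times\mathcal B;H^s)$.
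\end{lemm}
\begin{proof}
We argue as in the Banach-Saks theorem. For fixed $\kappa$, the map $R_\kappa$ is bounded in $H^{s+1}$, because $X_{a_\pm}$ are smooth vector fields on that space. Since
\[
|(R_{\kappa_i},R_{\kappa_j})_{H^s}|\le\|R_{\kappa_i}\|_{s+1}\|R_{\kappa_j}\|_{s-1},
\]
Lemma \ref{lem:weak} lets us choose the $\kappa_j$ inductively so that these inner products are at most $2^{-j}$ for $i<j$, uniformly in $(\eta,\mu)$. Then $\|N^{-1}\sum R_{\kappa_i}\|_s^2\le C/N$. The averages are bounded in $C^{l+1}$ independently of $N$. We may run this argument on a slightly larger parameter ball, so interpolation between $C^0$ and $C^{l+1}$ proves the lemma.
\end{proof}

\subsection{Averaging on the space of surfaces}
\begin{proof}[Proof of Proposition \ref{prop:fast}]
\underline{Step 1.} For each $\xi\in\Xi$ choose frequencies as in Lemma \ref{lem:strong}, with no frequency used twice. For a frequency $\kappa$ attached to $\xi$, set $\psi_{\pm\kappa}=\sqrt{\kappa/(2N)}\,a_\pm$. Let $\psi=\sum_j\psi_j$, a finite sum with $\p_1\psi_j=ij\psi_j$. Define the real objects
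\[
\chi=\sum_j\frac ij\psi_j,\qquad \bar X=\sum_{j>0}\frac ij[X_{\psi_j},X_{\psi_{-j}}],\qquad\hat X=-\sum_{j+j'\ne0}\frac{[X_{\psi_j},X_{\psi_{j'}}]}{2j(j+j')}.
\]
Then $\p_1\chi=-\psi$. Let $\cC(w)=-\cG[w]\big((\sigma\cH_w+gw_3+\phi_0\circ\Gamma_w)\cN_w\big)$, where $\cH_w$ is the mean curvature of $\Gamma_w$. This is a smooth map from the ball of $H^{s+1}$ to $H^s$. By Lemma \ref{lem:strong}, we may assume that $\cN\cdot(\cC+\bar X)(\eta e_3)$ is within $\eps/2$ of $V$ in $C^l$.

For small $w=(w',w_3)$, the surface $\Gamma_w$ is the graph of $\gr w=w_3\circ(\mathrm{id}+w')^{-1}$. The map $\gr$ is continuous on $H^{s+1}$, satisfies $\|\gr w\|_{s+1}\le C\|w\|_{s+1}$, and preserves the class $C_tH^{s+1}\cap C^1_tH^s$; see \cite{IKT}. Since $\p_1w=\p_1\Gamma_w-e_1$, the function $\eta=\gr w$ solves \eqref{main} if and only if
\begin{equation}\label{tangent}
\p_tw-\gamma\p_1w-\cC(w)-\sqrt\gamma X_\psi(w)\quad\text{is tangent to }\Gamma_w.
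\end{equation}

\underline{Step 2.} Let $\nu=\gamma^{-1/2}$, and let $\Phi$ be the time-one map of the vector field $\nu X_\chi+\nu^2\hat X$. For small $\nu$ it is defined on $\|z\|_{s+1}<\rho/2$, and it is smooth in $(z,\mu,\nu)$, including at $\nu=0$. The same is true in $H^s$. In particular $D\Phi(z)$ is invertible on $H^s$.

Let a dot denote the derivative at $\tau=0$ when $\psi$ is replaced by $\psi(\cdot+\tau e_1)$ in these constructions. Translating $\psi$ and $z$ together translates $\Phi(z)$, so that
\[
\p_1\big(\Phi(z)\big)=D\Phi(z)\p_1z+\dot\Phi(z).
\]
Consequently, with $w=\Phi(z)$,
\begin{equation}\label{push}
\gamma\p_1w+\cC(w)+\sqrt\gamma X_\psi(w)=D\Phi(z)\big(\gamma\p_1z+Z_\nu(z)\big),
\end{equation}
where $Z_\nu=(D\Phi)^{-1}\big(\nu^{-2}\dot\Phi+\nu^{-1}X_\psi\circ\Phi+\cC\circ\Phi\big)$. Taylor expansion in $\nu$ gives
\begin{align*}
\Phi&=\mathrm{id}+\nu X_\chi+\nu^2\big(\hat X+\tfrac12DX_\chi X_\chi\big)+O(\nu^3),\\
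\dot\Phi&=-\nu X_\psi+\nu^2\big(\dot{\hat X}-\tfrac12DX_\psi X_\chi-\tfrac12DX_\chi X_\psi\big)+O(\nu^3),\\
X_\psi\circ\Phi&=X_\psi+\nu DX_\psi X_\chi+O(\nu^2).
\end{align*}
The singular terms in $Z_\nu$ cancel. The dot multiplies the $(j,j')$ term of $\hat X$ by $i(j+j')$, so $\dot{\hat X}$ removes from $\frac12[X_\chi,X_\psi]$ all terms with $j+j'\ne0$. Hence
\[
Z_\nu=\cC+\dot{\hat X}+\tfrac12[X_\chi,X_\psi]+O(\nu)=\cC+\bar X+O(\nu)
\]
as smooth maps from $H^{s+1}$ to $H^s$. We set $\tilde V(u,\mu)=(-\na u,1)\cdot Z_\nu(ue_3)$. It is within $\eps$ of $V$ in $C^l$ for large $\gamma$.

\underline{Step 3.} The fields $X_a$ commute with reparametrizations of the surface and preserve the enclosed volume. The same is then true of their brackets and of $\Phi$. It follows that $u\mapsto\eta=\gr\Phi(ue_3)$ has the continuous inverse $\eta\mapsto\gr\Phi^{-1}(\eta e_3)$, provided that $\|u\|_{s+1}<\rho_1(b,s)$ and $\nu$ is small. It preserves the mean and the period in $x_1$, and it obeys the stated bound. The left-hand side of \eqref{push} has zero flux through $\Gamma_w$, so $\tilde V$ has mean zero.

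Finally, commutation with reparametrizations gives $D\Phi(z)(\tau_j\p_j\Gamma_z)=\tau_j\p_j\Gamma_{\Phi(z)}$ for smooth $\tau_j$, and by density for $\tau_j\in H^s$. Thus $D\Phi$ maps tangent fields onto tangent fields. By \eqref{push}, condition \eqref{tangent} holds for $w=\Phi(z)$ if and only if $\p_tz-\gamma\p_1z-Z_\nu(z)$ is tangent to $\Gamma_z$. For $z=ue_3$ this is \eqref{conj}.
\end{proof}

\section{Universal families}\label{sec:univ}
Let $E_1\subset E_0$ be real Hilbert spaces with a dense continuous embedding. Let $V(u,\mu)\in E_0$ be smooth for $u$ in an open subset of $E_1$ and $\mu$ in a finite-dimensional ball. Fix $n,k\ge1$. We denote by $\cP(E)$ the polynomial maps $\Rr^n\to E$ of degree at most $k$, and by $j^k$ the Taylor polynomial of degree $k$ at $z=0$. We give the variable $z_i$ the {\it weight} $i-1$, and a monomial the sum of the weights of its factors. For $P\in\cP(\Rr)$ with $P(0)=0$ and $W\in\cP(E_1)$, set
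\[
F_P(z)=(z_2,\dots,z_n,P(z)),\qquad\cJ(W,\mu,P)=j^k\big[V(W(z),\mu)-DW(z)F_P(z)\big]\in\cP(E_0).
\]
The equation $\cJ=0$ says that, to order $k$, the map $W$ carries solutions of $z'=F_P(z)$ to solutions of $\p_tu=V(u,\mu)$.

\begin{defi}\label{def:univ}
The family $V$ is $(n,k)$-universal at $(W_0,\mu_0)$ if the following hold, where $u_*=W_0(0)$ and $L=D_uV(u_*,\mu_0)$.
\begin{enumerate}
\item[(U1)] $\cJ(W_0,\mu_0,0)=0$, and $DW_0(0)$ is injective.
\item[(U2)] The derivative of $\cJ$ with respect to $(W,\mu)$ at $(W_0,\mu_0,0)$ is surjective.
\item[(U3)] The resolvent $(\lambda-L)^{-1}:E_0\to E_1$ exists and is uniformly bounded on $\{\RE\lambda\ge-\frac12,\ |\lambda|\ge\frac14\}$. The Riesz projection for the disc $|\lambda|<\frac14$ has rank $n$.
\end{enumerate}
\end{defi}

By (U1), $u_*$ is an equilibrium and $L$ is nilpotent on the $n$-dimensional range of $DW_0(0)$. So the spectrum in the disc is $\{0\}$. The derivative in (U2) is
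\begin{equation}\label{DJ}
(\dot W,\dot\mu)\mapsto j^k\big[D_uV(W_0(z),\mu_0)\dot W-D\dot W\,F_0+D_\mu V(W_0(z),\mu_0)\dot\mu\big].
\end{equation}
If monomials are ordered by degree and then by weight, its action on $\dot W$ is triangular with diagonal $L$.

\subsection{Persistence}
\begin{lemm}\label{lem:open}
(i) If $V$ is $(n,k)$-universal at $(W_0,\mu_0)$, then so is every smooth $\tilde V$ sufficiently close to $V$ in $C^{k+2}$, at a point that tends to $(W_0,\mu_0)$ as $\tilde V\to V$.

(ii) Let $E_j=\rH^{s+j}_{\kappa_0}=E_j^0\oplus E_j^\perp$, where $E^0_j$ consists of the functions independent of $x_1$. Suppose that $V$ commutes with translations in $x_1$, that its restriction to $E_1^0$ is $(n,k)$-universal at $(W_0,\mu_0)$, and that
\begin{equation}\label{perp}
\sup_{\RE\lambda\ge-1/2}\|(\lambda-L)^{-1}\|_{E_0^\perp\to E_1^\perp}<\infty.
\end{equation}
Then the conclusion of (i) holds for $\gamma\p_1+\tilde V$ on $E_1$, uniformly in $\gamma\in\Rr$.
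\end{lemm}
\begin{proof}
We prove (ii); the same argument without $E^\perp$ and $\gamma$ gives (i). The operator $\gamma\p_1$ vanishes on $E_1^0$ and is an imaginary scalar on each Fourier mode in $x_1$. These modes are orthogonal and invariant under $L$. Hence $\gamma\p_1+L$ satisfies (U3) and \eqref{perp} with bounds independent of $\gamma$.

Let $T_\gamma$ be the operator \eqref{DJ} for $\gamma\p_1+V$. It respects the splitting $E^0\oplus E^\perp$. Its first block is surjective and independent of $\gamma$. Its second block is triangular with diagonal $\gamma\p_1+L$, and the off-diagonal entries are independent of $\gamma$. So $T_\gamma$ has a right inverse bounded uniformly in $\gamma$.

For $\gamma\p_1+\tilde V$, the equation $\cJ(W,\mu,0)=0$ reads
\[
T_\gamma(W-W_0,\mu-\mu_0)+\mathcal R(W,\mu)=0,
\]
where $\mathcal R$ does not contain the term $\gamma\p_1$. Its value at $(W_0,\mu_0)$ tends to zero as $\tilde V\to V$, and its derivative is small near that point. The contraction principle gives a nearby solution at which the derivative is still surjective. This proves (U1) and (U2). The new linearization differs from $\gamma\p_1+L$ by an operator that is small in $\cL(E_1,E_0)$. A Neumann series preserves the resolvent bound in (U3), and the Riesz projection changes little, so its rank is preserved.
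\end{proof}

\subsection{Realization of flows}
\begin{prop}\label{prop:real}
Given $M,Y,r,\eps$ as in Theorem \ref{theo1}, there are $n,k$ with the following property. If $V$ is $(n,k)$-universal at $(W_0,\mu_0)$, then there exist $\mu$ arbitrarily close to $\mu_0$, an embedding $\iota$ of $M$ into an arbitrarily small neighborhood of $u_*$, a vector field $\tilde Y$ with $\|\tilde Y-Y\|_{C^r}<\eps$, and $c>0$ such that:
\begin{enumerate}
\item[(i)] $\iota$ maps integral curves of $c\tilde Y$ to solutions of $\p_tu=V(u,\mu)$;
\item[(ii)] $\iota$ maps asymptotically stable compact invariant sets, including $M$, to asymptotically stable sets;
\item[(iii)] $D_uV:E_1\to E_0$ is invertible at the image of each nondegenerate zero of $\tilde Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $n$ and $P_*$ be given by Lemma \ref{lem:ode}, let $d=\deg P_*$, and fix $k>nd+r$.

\underline{Step 1.} By (U1), (U2) and the implicit function theorem, for all small $P$ there is a solution $(W_P,\mu_P)$ of $\cJ(W,\mu,P)=0$, depending smoothly on $P$. Take the center manifold of Theorem \ref{theo:cm}, of class $C^{k+4}$, and write
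\[
u=u_*+a+h(a,\mu)+f,\qquad a\in E_c,\quad f\in E_1^s.
\]
Since $\{f=0\}$ is invariant, the equation takes the form
\begin{equation}\label{coord}
a'=Z(a,\mu)+O(\|f\|_{E_1}),\qquad f'=B(a,f,\mu)f,
\end{equation}
where $B$ has values in $\cL(E_1^s,E_0^s)$ and $B(0,0,\mu_0)=L|_{E_1^s}$.

Let $(a(z),f(z))$ be the coordinates of $W_P(z)$, with $\mu=\mu_P$. Then $Df\,F_P=Bf+O(|z|^{k+1})$. If $f_j$ were the lowest nonzero homogeneous term of $f$ and $0\le j\le k$, it would satisfy
\[
B(a(0),f(0),\mu_P)f_j-Df_j\,DF_P(0)z=0.
\]
For $P=0$ the operator on the left is triangular with invertible diagonal $L|_{E_1^s}$. It is therefore invertible for small $P$, and so $f(z)=O(|z|^{k+1})$. Moreover, $z\mapsto a(z)$ is a local diffeomorphism by (U1). We conclude that, in the coordinate $z$, the vector field on the center manifold is $F_P+\mathcal E_P$. The error $\mathcal E_P$ vanishes to order $k$ at $0$ and is bounded in $C^{k+1}$ on a fixed ball, uniformly for small $P$.

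\underline{Step 2.} For small $c>0$, let $\delta=c^{1/d}$, and put
\[
z_i=\delta c^{i-1}\hat z_i,\qquad\hat t=ct,\qquad P(z)=\delta c^nP_*(\hat z).
\]
A monomial of $P_*$ of degree $l\le d$ and weight $\varpi\le n-1$ appears in $P$ with the factor $\delta^{1-l}c^{n-\varpi}\le c^{1/d}$. So $P$ is small. In the variables $(\hat z,\hat t)$, the field $F_P$ becomes $F_{P_*}$. The error becomes $O(\delta^kc^{-n})=o(1)$ in $C^{r+1}$ on bounded sets. Lemma \ref{lem:ode} and Theorem \ref{theo:nh} now give $\iota$ and $\tilde Y$ satisfying (i), with $\iota(M)$ normally attracting inside the center manifold. At an equilibrium on $\iota(M)$ the linearization of \eqref{coord} is block triangular, which gives (iii).

\underline{Step 3.} Let $\mathcal A\subset M$ be asymptotically stable for $\tilde Y$. By normal attraction, its image $\mathcal A'\subset E_c$ is asymptotically stable for $Z(\cdot,\mu)$. Hence it has a smooth Lyapunov function $\ell$, which vanishes on $\mathcal A'$ and is positive and strictly decreasing along orbits nearby \cite{W}.

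Choose $T$ with $\|e^{TL}\|_{\cL(E_1^s)}\le\frac14$. Near $(u_*,\mu_0)$, the time-$T$ map is $C^1$ and preserves $\{f=0\}$. Therefore $\|f(T)\|\le\frac12\|f(0)\|$, and $a(T)$ differs from the time-$T$ image of $a(0)$ under $Z$ by at most $C\|f(0)\|$. For $C'$ large, $\ell(a)+C'\|f\|$ thus decreases strictly under the time-$T$ map near $\mathcal A'\times\{0\}$, except on that set. This gives stability. Nearby orbits of the map are precompact because $f\to0$, so they converge to $\mathcal A'\times\{0\}$. Continuous dependence on $[0,T]$ completes the proof of (ii).
\end{proof}

\section{Construction of a universal surface stress}\label{sec:constr}
Throughout this section $\sigma=2$, and $n,k$ are fixed. Until Subsection \ref{sub:perp}, all functions depend only on $x=x_2$, and $E_j=\rH^{s+j}(\T)$. We write $\langle f,h\rangle=\pi^{-1}\int_\T fh$, and denote by $\Pi$ the orthogonal projection onto the span of $\cos x$ and $\sin x$. Thus
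\begin{equation}\label{Pi}
\p\Pi f=\langle f,\sin\rangle\cos x-\langle f,\cos\rangle\sin x.
\end{equation}

\subsection{The deep layer model}
For small $\theta>0$, let
\[
Aw=-|D|w+2\theta\,\p(1-|D|^{-1})(w\sin x).
\]
We will see that this is the linearization at a flat, infinitely deep layer carrying the surface current $-2\theta\sin x$. The operator $A$ preserves parity. It acts on the cosine coefficients, and also on the sine coefficients, by
\begin{equation}\label{tri}
(Aw)_m=-mw_m+\theta(m-1)(w_{m-1}-w_{m+1}),\qquad m\ge1.
\end{equation}
For small $\theta$, the resolvent $(\lambda-A)^{-1}:E_0\to E_1$ is bounded uniformly in $\theta$ and in $\RE\lambda\ge-\frac12$. Since $(\lambda-A)\cos x=(\lambda+1)\cos x-\theta\cos2x$, we have in this half-plane
\begin{equation}\label{first}
(\lambda+1)(\lambda-A)^{-1}\cos x=\cos x+O(\theta)\quad\text{in }E_1,
\end{equation}
and similarly for $\sin x$. Define $R_j\in E_1$ by
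\[
R(\lambda)=(\lambda-A)^{-1}\cos x=\sum_{j\ge0}\lambda^jR_j.
\]

\begin{lemm}\label{lem:pole}
For small $\theta>0$ there is $\beta_*\in H^{-1}(\T)$ such that $Lw=Aw+\p\Pi(\beta_*w')$ preserves parity and satisfies (U3). On odd functions $L$ is invertible. On even functions $Lw=Aw+\ell(w)\cos x$ for a bounded functional $\ell$, and
\begin{equation}\label{chain}
LR_0=0,\qquad LR_j=R_{j-1}\quad(1\le j<n).
\end{equation}
\end{lemm}
\begin{proof}
For small $\theta$, the $L^2$ adjoint of $A$ has even eigenfunctions $\varphi_1,\dots,\varphi_n\in\rH^1$, with distinct real eigenvalues $\lambda_j$ near $-j$. We have $\langle\varphi_j,\cos\rangle\ne0$, since otherwise \eqref{tri} would show inductively that $\varphi_j$ is orthogonal to every $\cos mx$. For $\ell=\sum c_j\langle\varphi_j,\cdot\rangle$ we have $\ell(R(\lambda))=\sum c_j\langle\varphi_j,\cos\rangle/(\lambda-\lambda_j)$. By partial fractions, we can choose real $c_j$ such that
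\begin{equation}\label{char}
1-\ell(R(\lambda))=\frac{\lambda^n}{\prod_j(\lambda-\lambda_j)}.
\end{equation}
The odd primitive of $\sum c_j\varphi_j$ is $C^1$ and vanishes at $0$ and $\pi$. Dividing it by $-\sin x$, we obtain a continuous even function $\beta$ with $\ell(w)=\langle\beta w',\sin\rangle$. Set $\beta_*=\beta+\pi T\delta_0$, where $\delta_0$ is the Dirac mass at $0$ and $T>0$.

For even $w$ we have $w'(0)=0$, so \eqref{Pi} gives $Lw=Aw+\ell(w)\cos x$. Hence, on even functions,
\[
(\lambda-L)R(\lambda)=\big(1-\ell(R(\lambda))\big)\cos x,\qquad
(\lambda-L)^{-1}=(\lambda-A)^{-1}+\frac{R(\lambda)\,\ell\big((\lambda-A)^{-1}\,\cdot\,\big)}{1-\ell(R(\lambda))}.
\]
With \eqref{char}, the first identity gives \eqref{chain}. The second gives the resolvent bound in (U3) and shows that the Riesz projection has range in the span of $R_0,\dots,R_{n-1}$. By \eqref{chain} and $R_0\ne0$, its rank is $n$.

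For odd $w$ we have $Lw=Aw-\ell_-(w)\sin x$, where $\ell_-(w)=\langle\beta w',\cos\rangle+Tw'(0)$. By \eqref{first},
\[
1+\ell_-\big((\lambda-A)^{-1}\sin x\big)=\frac{\lambda+1+T(1+O(\theta))+O(1)}{\lambda+1},
\]
with error terms independent of $T$. For large $T$ this is bounded away from zero on $\RE\lambda\ge-\frac12$. So the resolvent on odd functions is bounded on that entire half-plane.
\end{proof}

\begin{lemm}\label{lem:indep}
The functions $R_0',\dots,R_{n-1}'$ are algebraically independent over $\Cc$.
\end{lemm}
\begin{proof}
For $\lambda$ near $0$, write $R(\lambda)=\sum_{m\ge1}\rho_m(\lambda)\cos mx$ and $F(z,\lambda)=\sum\rho_m(\lambda)z^m$, $|z|<1$. By \eqref{tri},
\begin{equation}\label{ode}
(\theta+z-\theta z^2)\p_zF+(\lambda-2\theta/z)F=z-\theta\rho_1,\qquad\rho_1=(\lambda+1)^{-1}.
\end{equation}
Let $\omega=\sqrt{1+4\theta^2}$. The leading coefficient vanishes at $z_+=(1+\omega)/(2\theta)>1$ and at $z_-=-1/z_+$. Thus $F$ extends holomorphically to $\Cc\setminus[z_+,\infty)$. The homogeneous equation has the solution
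\[
H(z,\lambda)=z^2(z-z_+)^{\varkappa}(z-z_-)^{-2-\varkappa},\qquad\varkappa=\frac{\lambda+1}\omega-1.
\]
Let $q(\lambda)=e^{2\pi i\varkappa}$. Analytic continuation around $z_+$ sends $(F,H)$ to $(F+\Delta H,qH)$, for some holomorphic function $\Delta(\lambda)$. Continuation around $z_-$ sends $(F,H)$ to $(F,q^{-1}H)$.

We claim that $\Delta(0)\ne0$. For $\lambda=0$ we have $\varkappa\in(-1,0)$, so \eqref{ode} has a power series solution at $z_+$. It differs from $F$ by a multiple of the multivalued function $H$. If $\Delta(0)=0$, this multiple vanishes and $F(\cdot,0)$ is entire. By \eqref{ode} it grows at most polynomially, so it is a polynomial, of some degree $d\ge1$. The coefficient of $z^{d+1}$ in \eqref{ode} then gives $\theta d\rho_d=0$, a contradiction.

On the solutions $F+cH$, the two continuations act by $c\mapsto\Delta+qc$ and $c\mapsto c/q$. The group they generate contains the translations by $q^j\Delta$. Hence $F$ can be continued to $F+cH$ for every $c\in\Delta\,\Zz[q]$, along loops that avoid the segment $[0,1/z_+]$. The function $F(1/z,\lambda)$ is single valued off this segment. Moreover,
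\[
\p_xR(\lambda)=\tfrac i2\big(z(\p_zF)(z,\lambda)-z^{-1}(\p_zF)(1/z,\lambda)\big),\qquad z=e^{ix}.
\]

Suppose now that a polynomial $\mathcal Q$ vanishes on $(R_0',\dots,R_{n-1}')$, that is, on the vector of the first $n$ Taylor coefficients in $\lambda$ of $\p_xR$. Fix $z=e^{ix}$ with $\p_zH(z,0)\ne0$. By continuation, $\mathcal Q$ vanishes on the first $n$ Taylor coefficients of $\p_xR+\frac i2cz\p_zH$ for every $c\in\Delta\,\Zz[q]$. A polynomial that vanishes on a coset of an additive subgroup of $\Cc^n$ also vanishes on the corresponding coset of its complex span. Since $\Delta(0)\ne0$ and $q'(0)\ne0$, the functions $q^j\Delta\,\p_zH$ span $\Cc[\lambda]/(\lambda^n)$. Hence $\mathcal Q=0$.
\end{proof}

\begin{prop}\label{prop:model}
There exist a multiple $u_0$ of $\cos x$ and an even polynomial $p\mapsto Q(x,p,\mu)$, with coefficients smooth in $(x,\mu)$, such that
\begin{equation}\label{model}
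V_\infty(u,\mu)=A(u-u_0)+\p\Pi\,Q(x,u',\mu)
\end{equation}
is $(n,k)$-universal.
\end{prop}
\begin{proof}
Let $W_0(z)=\sum_{j=1}^nz_jR_{j-1}$. By Lemma \ref{lem:indep}, for each $l\ge0$ the linear map
\[
\beta\mapsto\big\langle\beta\,(\p_xW_0(z))^l,\sin\big\rangle
\]
takes $C_c^\infty(\T\setminus\{0,\pi\})$ onto the homogeneous polynomials of degree $l$ in $z$. Choose a finite-dimensional subspace on which it is onto, and let $\mu=(\beta_0,\dots,\beta_k)$ range over the product of these subspaces. Consider the family
\begin{equation}\label{model0}
Lw+\p\Pi\sum_{l=0}^k\beta_l(w')^l
\end{equation}
at $(W_0,0)$. Lemma \ref{lem:pole} gives (U1) and (U3).

The operator \eqref{DJ} is $L\dot W-D\dot WF_0+t(z)\cos x+\tilde t(z)\sin x$. The polynomials $t,\tilde t$ are determined by $\dot\mu$, and $t\in\cP(\Rr)$ can be prescribed arbitrarily. On even functions the map $(w,t)\mapsto Lw+t\cos x$ is onto, because $A$ is invertible. By triangularity we can attain any even right-hand side, which fixes $t$ and a choice of $\dot\mu$. The odd part is then solved using the invertibility of $L$ on odd functions. So \eqref{model0} is universal.

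The space $C_c^\infty(\T\setminus\{0,\pi\})$ is dense in $H^{-1}(\T)$. By Lemma \ref{lem:open}(i), we may replace $\beta_*$ by a function in this space. We obtain a universal family $Aw+\p\Pi\sum\tilde\beta_l(x,\mu)(w')^l$, defined on a ball on which $|w'|<1$. All the $\tilde\beta_l$ are supported in a fixed compact subset of $\T\setminus\{0,\pi\}$. Let $u_0$ be a multiple of $\cos x$ with $|u_0'|\ge2$ on this set, and put $u=u_0+w$. There we have $|u'|\ge1$ and $w'=\operatorname{sgn}(u_0')|u'|-u_0'$. Approximate $|p|$ by an even polynomial, in $C^{k+2}$ on $\{1\le|p|\le\|u_0'\|_{L^\infty}+1\}$. Another application of Lemma \ref{lem:open}(i) gives \eqref{model}.
\end{proof}

\subsection{Layers of finite depth}
\begin{prop}\label{prop:finite}
Let $b$ be sufficiently large and $g\ge0$ sufficiently small. For every $\eps>0$ there is a family $V$ of the form \eqref{V} whose restriction to functions of $x_2$ is $(n,k)$-universal, with an equilibrium $\eta_*=W_0(0)$ satisfying $\|\eta_*\|_{s+1}<\eps$.
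\end{prop}
\begin{proof}
\underline{Step 1.} Let $\tau(x)=-4\theta\sin x$, and let $q_b$ be the multiple of $\cos x$ defined by $\cG_{33}q_b=\cG_{32}\tau$. Then
\[
V^0(\eta)=\cN\cdot\cG[\eta]\big(\tau e_2-(2\cH(\eta)+g\eta+q_b)\cN\big)
\]
vanishes at $\eta=0$. Let $(v,S)$ be the corresponding flow in the flat layer. By \eqref{shape2}, the operator $A_b=DV^0(0)$ is
\[
A_bh=-\p(hv_2)+\cG_{32}\big(\p(hS_{22})+q_bh'\big)+\cG_{33}\big(\p(h\tau)-gh+2h''\big),\qquad S_{22}=4v_2'-q_b.
\]
As $b\to\infty$, the matrix \eqref{matrix} multiplied by $2|m|$ tends to the identity, uniformly in $m\ne0$. Hence $q_b\to0$ and $v_2\to\tau/2$. It follows that $A_b\to A$ in $\cL(E_1,E_0)$ as $b\to\infty$ and $g\to0$.

Next, $\cG_{32}=-imc_b(m)$, where $c_b(m)=b^2/(2\cosh^2bm+2b^2m^2)$. The ratio $|m|c_b(m)/c_b(1)$ tends to zero uniformly in $|m|\ge2$. Therefore $-\cG_{32}/c_b(1)\to\p\Pi$ in $\cL(H^s)$. With $Q_b=-Q/c_b(1)$, the family
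\[
V_b(u,\mu)=A_b(u-u_0)+\cG_{32}Q_b(x,u',\mu)
\]
converges to \eqref{model} on bounded sets. By Lemma \ref{lem:open}(i), it is universal for large $b$ and small $g$. We fix such $b$ and $g$.

\underline{Step 2.} Let $2d\ge2$ bound the degree of $Q_b$ in $p$. By \eqref{symbol},
\[
\mathfrak m\big((1,\pm j),(0,p)\big)=\frac{1+p^2}{2\sqrt{1+j^2}}\Big(1+\frac{p^2}{1+j^2}\Big)^{-\mez}=:\mathfrak m_j(p).
\]
All Taylor coefficients of $(1+t)^{-1/2}$ are nonzero. By a Vandermonde determinant, the Taylor polynomials of degree $2d$ of $\mathfrak m_1,\dots,\mathfrak m_{d+1}$ thus form a basis of the even polynomials of degree at most $2d$. For $0<\delta<1$ we can therefore find smooth $a_j(x,\mu)=O(\delta^{1-2d})$ such that
\begin{equation}\label{force}
\sum_{j=1}^{d+1}j\,a_j\mathfrak m_j(p)=\tau(x)+\delta Q_b(x,p/\delta,\mu)+p^{2d+2}\sum_{j=1}^{d+1}a_jr_j(p),
\end{equation}
with fixed functions $r_j$ analytic near $0$.

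Let $\Xi=\{(1,\pm j):1\le j\le d+1\}$. Put $a_{(1,j)}=a_j+C_\delta$ and $a_{(1,-j)}=C_\delta$, with a constant $C_\delta$ so large that all these functions are positive. Finally, let $\phi_0=q_b+\delta\,\cG_{33}^{-1}A_bu_0$, which is a trigonometric polynomial. This defines $V$.

For $\eta=\eta(x_2)$, the $e_2$ component of the force in \eqref{V} is \eqref{force} with $p=\eta'$. The $e_1$ component has no effect, by Lemma \ref{lem:symbol}(i). For $\eta=\delta u$ the last term in \eqref{force} is $O(\delta^3)$. Lemma \ref{lem:G} now shows that, on bounded sets and with all derivatives,
\[
\delta^{-1}V(\delta u,\mu)\longrightarrow A_bu-A_bu_0+\cG_{32}Q_b(x,u',\mu)=V_b(u,\mu)\qquad\text{as }\delta\to0.
\]
By Lemma \ref{lem:open}(i), the restriction of $V$ is universal for small $\delta$, with $\|\eta_*\|_{s+1}=O(\delta)$.
\end{proof}

\subsection{Perturbations that depend on $x_1$}\label{sub:perp}
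The force along $e_1$ is large, and it does act on such perturbations. We show that it contributes only a transport term and terms of lower order.

\begin{lemm}\label{lem:perp}
Let $V$ be of the form \eqref{V}, let $\eta_*=\eta_*(x_2)$, and let $L=D_\eta V(\eta_*,\mu_0)$. If $\|\eta_*\|_{s+1}$ is less than a constant depending only on $(b,s)$, then \eqref{perp} holds for all sufficiently large $\kappa_0$.
\end{lemm}
\begin{proof}
Write $V=2\Psi[\eta]\cH(\eta)+\cN\cdot Z(\eta)$. By Lemma \ref{lem:G}, $Z$ is smooth with values in $H^{s+1}$. The derivative of the second term is $f\mapsto-Z_j\p_jf+\cN\cdot DZf$, and $f\mapsto\cN\cdot DZf$ is compact from $H^{s+1}$ to $H^s$. By Lemma \ref{lem:symbol}(i), the derivative of the first term at $\eta=0$ is $-|D|$ plus a smoothing operator. Thus
\[
L=-|D|-Z_j(\eta_*)\p_j+\mathcal K+\mathcal E,\qquad\|\mathcal E\|_{H^{s+1}\to H^s}\le C(b,s)\|\eta_*\|_{s+1}\le\tfrac14,
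\]
with $\mathcal K:H^{s+1}\to H^s$ compact. Compactness gives $\|\mathcal Kf\|_s\le\frac18\|f\|_{s+1}+C\|f\|_{s+1/2}$. Integration by parts and the Kato-Ponce commutator estimate \cite{KP} give
\[
|\RE(Z_j\p_jf,f)_{H^{s+1/2}}|\le C\|Z\|_{s+1}\|f\|_{s+\mez}^2.
\]
Hence, for $\RE\lambda\ge-\frac12$,
\[
\RE\big((\lambda-L)f,f\big)_{H^{s+1/2}}\ge\tfrac12\|f\|_{s+1}^2-C_1\|f\|_{s+\mez}^2,
\]
with $C_1$ independent of $\kappa_0$. On $E_1^\perp$ all frequencies have size at least $\kappa_0$, so $\|f\|^2_{s+1/2}\le\kappa_0^{-1}\|f\|_{s+1}^2$. For $\kappa_0\ge4C_1$ the Lax-Milgram theorem gives \eqref{perp}, with bound $4$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{The Stokes problem}
\begin{proof}[Proof of Theorem \ref{theo1}]
By reflection in $x_1$ we may assume that $\gamma>0$. Rescaling time multiplies $(\gamma,\sigma,g,\phi)$ by a common factor, so we may take $\sigma=2$. If $\eta$ solves \eqref{main} with depth $Kb$, gravity $g/K^2$ and pressure $\phi$, then $K^{-1}\eta(Kx,Kt)$ solves it with depth $b$, gravity $g$, pressure $K\phi(Kx)$, and the same $\gamma$ and $\sigma$.

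Take $n,k$ from Proposition \ref{prop:real}. Choose $K\in\Nn$ so large that Proposition \ref{prop:finite} applies with depth $Kb$ and gravity $g/K^2$, and work with these values. Take the family $V$ given by that proposition, with $\eta_*$ so small that $\|\eta_*\|_{s+1}<\rho_1$ and Lemma \ref{lem:perp} applies. Choose $\kappa_0$ by Lemma \ref{lem:perp}. The hypotheses of Lemma \ref{lem:open}(ii) now hold.

Apply Proposition \ref{prop:fast} with $l=k+2$ and an error below the tolerance of Lemma \ref{lem:open}(ii), which does not depend on $\gamma$. For every $\gamma\ge\gamma_0$, equation \eqref{main} is then conjugate to the $(n,k)$-universal family $\gamma\p_1+\tilde V$ on $\rH^{s+1}_{\kappa_0}$. Proposition \ref{prop:real} provides a parameter $\mu$, and hence a pressure, together with $\tilde Y$, $c$ and an embedding of $M$. Composing with the conjugacy and undoing the scalings, we obtain (i) and (ii) with $K_1=K\kappa_0$ and $K_2=K$. The bound $\|\eta\|_{H^{s+1}}<\eps$ holds because $\eta_*$, the error in Proposition \ref{prop:fast} and the neighborhood in Proposition \ref{prop:real} can all be taken arbitrarily small after $K$ has been fixed.
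\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Let $M$ be the disjoint union of $S^3$ and the unit tangent bundle of a compact hyperbolic surface. On $S^3$, let $Y$ have $N$ hyperbolic sinks, $N$ hyperbolic sources and $N$ hyperbolic attracting periodic orbits. On the other component, let $Y$ generate the geodesic flow. This is a transitive Anosov flow. All these properties persist under $C^1$-small perturbations of $Y$, so Theorem \ref{theo1} applies.
\end{proof}

\subsection{The Navier-Stokes problem}
\begin{proof}[Proof of Theorem \ref{theo2}]
Measuring lengths in units of $b$, and replacing $(p,\phi)$ by $(bp,b\phi)$, turns the steady problem into one with depth $1$, inertia parameter $\alpha=b$, gravity $gb^2$, and the same $\gamma$ and $\sigma$. It therefore suffices to find $N$ traveling waves for depth $1$ and $\alpha=g=0$ that persist for small $(\alpha,g)$.

Carry out the preceding proof with depth $1$, $g=0$, and a field $Y$ with $N$ hyperbolic zeros. By Proposition \ref{prop:real}(iii), we obtain a pressure and $N$ distinct zeros $u_i$ of $\gamma\p_1+\tilde V$ at which the derivative is invertible. We keep the scaled variables and the map $\Phi$ of that proof.

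For $w$ near $\Phi(u_ie_3)$, solve the steady equations in \eqref{sys} below $\Gamma_w$, omitting the kinematic condition. We use the flattened form \eqref{flat}, in the space where $(\na v,p)\in L^2_yH_x^{s-1/2}$. In this space $v\in L^\infty_yH^{s-1/2}_x$, so $(v-\gamma e_1)\cdot\na v$ is a body force in $L^2_yH_x^{s-1/2}$ that depends smoothly on $(v,w)$. The implicit function theorem gives a solution for small $(\alpha,g)$. Its trace differs from the trace at $\alpha=g=0$ by a smooth function $\mathcal R(w,\alpha,g)\in H^s$, which has zero flux through $\Gamma_w$ and vanishes at $\alpha=g=0$. By \eqref{push}, the kinematic condition for $w=\Phi(ue_3)$ is
\[
\gamma\p_1u+\tilde V(u,\mu)+(-\na u,1)\cdot D\Phi(ue_3)^{-1}\mathcal R\big(\Phi(ue_3),\alpha,g\big)=0\quad\text{in }\rH^s_{\kappa_0}.
\]
A second application of the implicit function theorem gives a solution near each $u_i$ for all small $(\alpha,g)$. The corresponding surfaces $\gr\Phi(ue_3)$ are distinct and have mean zero.
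\end{proof}

\appendix
\section{}
\subsection{Invariant manifolds}
We use the following two known theorems. Note that (U3) implies that $L$ generates an analytic semigroup on $E_0$.

\begin{theo}\label{theo:cm}
Let $V$ be a smooth family as in Section \ref{sec:univ}, with $V(u_*,\mu_0)=0$. Suppose that $L=D_uV(u_*,\mu_0)$ satisfies (U3) and that its spectrum in $|\lambda|<\frac14$ is $\{0\}$. Let $E_j=E_c\oplus E_j^s$ be the splitting given by the Riesz projection.
\begin{enumerate}
\item[(i)] \cite[Chapter 8]{L} For each $T>0$, and for initial data and parameters near $(u_*,\mu_0)$, the equation $\p_tu=V(u,\mu)$ has a solution in $C([0,T];E_1)\cap C^1([0,T];E_0)$. It is a $C^1$ function of the data and parameters, and its derivative with respect to the data at $(u_*,\mu_0)$ is $e^{tL}$.
\item[(ii)] \cite{Mi}, \cite[Chapter 2]{HI} For each $l\ge2$ there is a $C^l$ map $h(a,\mu)\in E_1^s$, defined for $a\in E_c$ near $0$ and $\mu$ near $\mu_0$, with $h(0,\mu_0)=0$ and $D_ah(0,\mu_0)=0$, such that $\{u_*+a+h(a,\mu)\}$ is locally invariant.
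\end{enumerate}
\end{theo}

Solutions near $u_*$ are unique in the class in (i), by the maximal $L^2$ regularity of analytic semigroups in Hilbert spaces.

A compact invariant $C^l$ manifold of a flow on $\Rr^n$ is {\it $l$-normally attracting} if, for some $t>0$, the linearized time-$t$ map satisfies $\|U_t\|\,\|T_t^{-1}\|^j<1$ at every point for $0\le j\le l$. Here $T_t$ and $U_t$ are its actions on the tangent bundle and on the normal quotient bundle.

\begin{theo}[\cite{F1, HPS}]\label{theo:nh}
Let $l\ge2$. A compact $l$-normally attracting invariant manifold without boundary of a $C^l$ vector field is asymptotically stable, with asymptotic phase. Every $C^l$-close vector field has a $C^l$-close invariant manifold with the same properties.
\end{theo}

\subsection{Flows inside scalar differential equations}
\begin{lemm}\label{lem:ode}
Given $M,Y,r,\eps$, there exist $n$ and a polynomial $P_*$ on $\Rr^n$ such that $P_*(0)=0$, every monomial of $P_*$ has weight at most $n-1$, and $F_{P_*}$ has an $(r+1)$-normally attracting invariant manifold diffeomorphic to $M$, on which it is within $\eps/2$ of $Y$ in $C^r$.
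\end{lemm}
\begin{proof}
\underline{Step 1.} We use the derivative embedding of Takens \cite{T}. After a small smooth perturbation, $Y$ has finitely many zeros, each with simple eigenvalues. Let $q=2\dim M+1$. For a generic smooth function $y$ on $M$, the map $\jmath=(y,Yy,\dots,Y^{q-1}y)$ is an embedding into $\Rr^q$. Indeed, if $Y(m)\ne0$, varying the jet of $y$ at $m$ moves $\jmath(m)-\jmath(m')$ for $m'\ne m$, and $D\jmath(m)v$ for $v\ne0$, in all $q$ directions. The pairs $(m,m')$ and $(m,v)$ form manifolds of dimension $q-1$, so transversality applies. At the zeros, it suffices that $y$ separate them and that $dy$ be a cyclic vector for $DY^T$.

Adding a constant to $y$, we may assume that $0\notin\jmath(M)$. Choose a smooth function $P_0$ on $\Rr^q$ with $P_0\circ\jmath=Y^qy$. Then $\jmath$ maps $Y$ to the field $F_{P_0}$ on $\Rr^q$.

\underline{Step 2.} We make $\jmath(M)$ attracting by means of a weighted Gramian, as in \cite{Ko}. Let $U_t(m)$ be the linearized flow on the normal bundle. Let $e_t(m)$ be the pullback under $U_t(m)$ of the normal class of the last coordinate vector. The variational equation is a scalar linear equation of order $q$, so it is controllable through its last component on any time interval. Hence the vectors $e_t(m)$, $0\le t\le1$, span the normal fiber. For $\Lambda>0$, the tensor
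\[
G(m)=\int_0^1(1-t)e^{-2\Lambda t}\,e_t(m)\otimes e_t(m)\,dt
\]
is therefore smooth and positive definite. Along an orbit, in the trivialization given by $U_t$, it satisfies $G'\ge-e_t\otimes e_t+2\Lambda G$.

Add to $P_0$ a smooth function that vanishes on $\jmath(M)$ and has normal differential $-\frac12G^{-1}e_0$. The flow on $\jmath(M)$ is unchanged. In the same trivialization, the normal variational equation becomes $\omega'=-\frac12(e_t\cdot G^{-1}\omega)e_t$. Thus
\[
(\omega\cdot G^{-1}\omega)'=-(e_t\cdot G^{-1}\omega)^2-G^{-1}\omega\cdot G'G^{-1}\omega\le-2\Lambda\,\omega\cdot G^{-1}\omega.
\]
For large $\Lambda$ the manifold is $(r+1)$-normally attracting. By Theorem \ref{theo:nh}, we may replace the modified $P_0$ by a polynomial $P_1$ that is $C^{r+1}$-close to it near $\jmath(M)$. Since $0\notin\jmath(M)$, we can also require $P_1(0)=0$.

\underline{Step 3.} Choose $n>q$ larger than the weight of every monomial of $P_1$. For small $\vartheta>0$, consider
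\begin{equation}\label{lift}
\Big(1+\vartheta\frac d{dt}\Big)^{n-q}y^{(q)}=P_1\big(y,\dots,y^{(q-1)}\big).
\end{equation}
Solved for $y^{(n)}$, this is the system $z'=F_{P_*}(z)$ on $\Rr^n$, where $P_*(0)=0$ and all monomials of $P_*$ have weight at most $n-1$. In the variables $\vartheta^iy^{(q+i)}$, $0\le i<n-q$, it is a fast-slow system whose fast eigenvalues all equal $-1/\vartheta$. Its reduced system is $F_{P_1}$. By Fenichel's theorem \cite{F2}, over any given ball it has a slow manifold that attracts at a rate of order $1/\vartheta$, and the vector field on this manifold converges to $F_{P_1}$ in $C^{r+1}$ as $\vartheta\to0$. Applying Theorem \ref{theo:nh} inside the slow manifold gives the required invariant manifold of \eqref{lift}.
\end{proof}

\end{document}
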